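\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem*{thm-m}{Main Theorem}
\newtheorem{fact}[defn]{Fact}
\newtheorem{conv}[defn]{Convention}
\newtheorem{claim}[defn]{Claim}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{obs}[defn]{Observation}
\newtheorem{ntn}[defn]{Notation}
\newtheorem{disc}[defn]{Discussion}
\newtheorem{qst}[defn]{Question}

\newcommand{\br}{\vspace{2mm}}
\newcommand{\tlf}{\trianglelefteq}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\bdd}{\operatorname{bdd}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\mon}{\mathfrak{C}}
\newcommand{\de}{\mathcal{D}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

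\title{Low theories eliminate hyperimaginaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every low simple theory eliminates hyperimaginaries. This extends both the theorem of Pillay and Poizat for stable theories and Buechler's theorem on Lascar strong types. Consequently, everywhere on the low side of the corresponding dividing line in Keisler's order, canonical bases are sets of imaginaries, forking is thorn-forking, and type-definable subgroups of definable groups are intersections of definable subgroups.
\end{abstract}

\maketitle

Keisler's order has revealed an unexpected variety among the simple theories. Malliaris and Shelah found infinitely many classes there \cite{MS-inf}, then incomparable classes, by means of a new family of simple theories $T_f$ \cite{MS-new}, and then continuum many classes \cite{MS-cont}. All of these examples are \emph{low}: for each formula, dividing is always witnessed by $k$-inconsistency for one fixed $k$. Ulrich \cite{ulrich} proved that the low theories form a dividing line in Keisler's order. One would like this line to carry a structure theory, as stability does. So it is natural to ask which of the basic theorems about stable theories hold for all low theories, however varied these turn out to be.

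A main test is the elimination of hyperimaginaries. In a simple theory the canonical base of a type exists, by work of Hart, Kim and Pillay \cite{HKP}, but a priori only as the class of a type-definable equivalence relation. Much of geometric stability theory needs it to be a set of ordinary imaginaries. Hyperimaginaries are eliminated in stable theories (Pillay and Poizat \cite{PP}) and in supersimple theories (Buechler, Pillay and Wagner \cite{BPW}). Finitary hyperimaginaries are eliminated in small theories (Kim \cite{kim}), and for CM-trivial simple theories the general case reduces to the finitary one (Palac\'in and Wagner \cite{PW}). For low theories, Buechler \cite{buechler} proved in 1999 that Lascar strong types are strong types, which amounts to eliminating the \emph{bounded} hyperimaginaries; see also Shami \cite{shami}. To our knowledge the unbounded case has been open since then. The stable forking conjecture would have given a route to it, but that conjecture was recently refuted by Freitag and Mutchnik \cite{FM}.

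\begin{thm-m}[Theorem \ref{t:main} below]
Every low theory eliminates hyperimaginaries.
\end{thm-m}

The proof for stable theories uses definability of types, and the proof for supersimple theories uses an ordinal-valued global rank. Neither is available here. In their place we use a reversible ``random walk'' through models, in which each step forgets whatever two neighboring models do not know about each other. The central result, Theorem \ref{t:mix}, says that for a given formula all such walks mix within a fixed finite time. It is proved by taking an ultraproduct of slower and slower walks. It forces a minimal base for a formula to have no small deformations, and for such a base Buechler's argument can be adapted to give imaginaries.

\tableofcontents

\section{Notation and preliminaries}

\begin{conv} \label{conv} Throughout:
\begin{enumerate}
\item $T$ is a complete simple theory with monster model $\mon$. Sets and models are small. Tuples may be infinite; a formula mentions only finitely many of their entries.
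\item Until Theorem $\ref{t:main}$, $T$ is countable. This enters only through Claim $\ref{c:long}$.
\end{enumerate}
\end{conv}

\begin{defn}[Low, \cite{buechler}, \cite{shami}] \label{d:low}
The simple theory $T$ is \emph{low} if for every formula $\varphi(x,y)$ there is $k = k(\varphi) < \omega$ such that for every indiscernible sequence $\langle a_j : j < \omega \rangle$, if $\bigwedge_{j<k} \varphi(x,a_j)$ is consistent then $\{ \varphi(x,a_j) : j < \omega \}$ is consistent.
\end{defn}

For equivalent definitions see \cite{casanovas}. Stable theories are low, as are theories of SU-rank one. A low theory need not be supersimple, and a supersimple theory need not be low \cite{CK}. Any theory interpretable with parameters in a low theory is low. [Why? By Ramsey's theorem and compactness, an indiscernible sequence in the interpreted theory has the same type as the image of an indiscernible sequence of real tuples.] In particular this applies to reducts, to $T^{\eq}$, and to expansions by constants.

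\begin{defn}
A \emph{hyperimaginary} is the class $a/E$ of a tuple $a$ under an equivalence relation $E$ which is type-definable over $\emptyset$. We write $f \in \dcl(e)$ when every automorphism fixing $e$ fixes $f$, and $f \in \bdd(e)$ when $f$ has a small orbit under these automorphisms. Call $e$ \emph{boundedly closed} if $\bdd(e) = \dcl(e)$, and \emph{eliminable} if it is interdefinable with a set of imaginaries. $T$ \emph{eliminates hyperimaginaries} if every hyperimaginary is eliminable.
\end{defn}

Recall that $a/E$ is eliminable if and only if $E$ agrees, on the realizations of $\tp(a)$, with an intersection of $\emptyset$-definable equivalence relations. Any small set of hyperimaginaries is interdefinable with a single hyperimaginary. So is $\bdd(e)$, and so is any intersection of such classes, and we treat these as boundedly closed hyperimaginaries. For these matters, and for the next fact, see \cite{HKP}, \cite{wagner} or \cite{casanovas}.

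\begin{fact} \label{f:basic} Let $T$ be simple and let $e, f$ be hyperimaginaries.
\begin{enumerate}
\item Nonforking independence $\ind$ on hyperimaginaries satisfies invariance, symmetry, transitivity, extension and finite character, and $a \ind_e \bdd(e)$ always holds. If $a \ind_e b$ then $\bdd(a) \cap \bdd(b) \subseteq \bdd(e)$. If $M$ is a model then $\bdd(M) = \dcl(M)$, and a type finitely satisfiable in $M$ does not fork over $M$.
\item $($Kim's lemma.$)$ The following are equivalent, and mean that $\varphi(x,a)$ does not fork over $e$:
\begin{enumerate}
\item some $b$ satisfies $\varphi(b,a)$ and $b \ind_e a$;
\item $\{ \varphi(x,a_j) : j < \omega \}$ is consistent for every $e$-indiscernible sequence $\langle a_j : j < \omega \rangle$ in $\tp(a/e)$;
\item $\{ \varphi(x,a_j) : j < \omega \}$ is consistent for some Morley sequence in $\tp(a/e)$.
\end{enumerate}
\item $($Independence theorem.$)$ Suppose $e$ is boundedly closed, $a_0 \ind_e a_1$, $b_0 \equiv_e b_1$, and $b_\ell \ind_e a_\ell$ for $\ell = 0,1$. Then there is $b \ind_e a_0 a_1$ with $b a_\ell \equiv_e b_\ell a_\ell$ for $\ell = 0,1$.
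\item $($Canonical bases.$)$ Suppose $e_i \in \bdd(f)$ and $b \ind_{e_i} f$ for each $i$ in a nonempty index set. Then $b \ind_e f$ for $e = \bigcap_i \bdd(e_i)$, since the canonical base of $b$ over $\bdd(f)$ lies in each $\bdd(e_i)$. Here $b$ may be a hyperimaginary.
\item $($Local ranks.$)$ Let $b$ be a real tuple and $A$ a real set. For a formula $\psi$ and $m < \omega$, the rank $D(b/A,\psi,m)$ is finite, with a bound depending only on $\psi, m$. It cannot increase when $A$ grows, and ``$D(b/A,\psi,m) \geq n$'' is a type-definable condition on $b$. For real $B$, we have $b \ind_A B$ if and only if $D(b/AB,\psi,m) = D(b/A,\psi,m)$ for all $\psi, m$.
\end{enumerate}
\end{fact}

The following will be our only way of moving a formula from one base to another. It includes the case $f \in \bdd(e)$.

\begin{obs} \label{o:base}
If $\varphi(x,a)$ does not fork over $f$, and $a \ind_e f$, then $\varphi(x,a)$ does not fork over $e$.
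\end{obs}

\begin{proof}
By extension choose $b$ with $\varphi(b,a)$ and $b \ind_f ae$. Then $a \ind_{ef} b$, so $a \ind_e b$ by transitivity.
\end{proof}

The next claim says that if two sets are conjugate over $w$, then neither knows strictly more about $w$ than the other.

\begin{claim} \label{c:drift}
Let $w$ be a hyperimaginary and $A, B$ real sets. Suppose some automorphism fixes $w$ and maps $A$ onto $B$. If $w \ind_A B$, then $w \ind_B A$.
\end{claim}

\begin{proof}
Fix a real tuple $b_*$ with $w \in \dcl(b_*)$. Well-order the pairs $(\psi,m)$, where $\psi$ has its object variables among those of $b_*$, and write $\bar{D}(b/X)$ for the resulting sequence of local ranks. For a real set $X$ let
\[ P(X) = \{ b : b \equiv_w b_* \mbox{ and } b \ind_w X \}. \]
This is nonempty and type-definable. By \ref{f:basic}(5) and compactness, maximizing one coordinate at a time, $\bar{D}(b/X)$ attains a lexicographic maximum $\rho(X)$ on $P(X)$. The automorphism shows that $\rho(A) = \rho(B)$.

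Choose $b \in P(A)$ attaining $\rho(A)$. By extension we may assume $b \ind_{wA} B$. Then $b \ind_w AB$, so $b \in P(B)$. Also $b \ind_A B$, because $w \ind_A B$. Hence, coordinatewise,
\[ \bar{D}(b/B) \geq \bar{D}(b/AB) = \bar{D}(b/A) = \rho(B). \]
By the maximality of $\rho(B)$ equality holds, so $b \ind_B A$. Since $w \in \dcl(b)$ we are done.
\end{proof}

Finally, in a low theory forking over models obeys {\L}o\'s's theorem.

\begin{claim} \label{c:los}
Suppose $T$ is low and $\de$ is an ultrafilter on $\omega$. For $n < \omega$ let $M_n \preceq N_n \models T$ and $a_n \in N_n$. In $\prod_n N_n/\de$, let $M = \prod_n M_n/\de$ and $a = \langle a_n : n < \omega \rangle/\de$. Then $\varphi(x,a)$ forks over $M$ if and only if $\{ n : \varphi(x,a_n) \mbox{ forks over } M_n \} \in \de$.
\end{claim}

\begin{proof}
Enlarging the $N_n$'s changes nothing. So we may assume that $N_n$ contains an $M_n$-indiscernible sequence $\langle a_{n,j} : j < \omega \rangle$ starting with $a_n$, in which the type of each term over $M_n$ and the earlier terms is finitely satisfiable in $M_n$. By {\L}o\'s's theorem the sequence of ultraproducts has the same two properties over $M$. So all of these are Morley sequences over their respective models. By Kim's lemma and lowness, in each case $\varphi$ forks if and only if the first $k = k(\varphi)$ terms satisfy $\neg \exists x \bigwedge_{j<k} \varphi(x,y_j)$. Apply {\L}o\'s's theorem to this formula.
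\end{proof}

\vspace{5mm}

\section{Construction}

In this section we define walks, show that any two models begin one, and check that walks are closed under ultraproducts. The index set $J$ will be either $\omega$ or an ultrapower of $(\omega,<)$. We write $M_{\leq i}$ for $\bigcup_{j \leq i} M_j$, and similarly $M_{\geq i}$.

\begin{defn} \label{d:walk}
A \emph{walk} indexed by $J$ is a sequence of models $\langle M_i : i \in J \rangle$ together with an automorphism $\sigma$ of $\mon$, such that for every $i \in J$:
\begin{enumerate}
\item[(a)] $M_{\leq i} \ind_{M_i} M_{\geq i}$;
\item[(b)] $\sigma$ maps $M_i$ onto $M_{i+2}$;
\item[(c)] some automorphism agrees with $\sigma$ on $M_i$ and fixes $M_{i+1}$ pointwise.
\end{enumerate}
When $J$ is not mentioned, it is $\omega$.
\end{defn}

The models do not form an increasing chain. Condition (a) is a Markov property and (b) says that the walk is stationary. Condition (c) is reversibility: seen from $M_{i+1}$, the next model is an independent copy of the previous one, and $\sigma$ is the copying map.

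\begin{disc} \label{disc:hilbert}
\emph{The picture to have in mind is von Neumann's method of alternating projections. Imagine that $M_0$ and $M_1$ are lines in a Hilbert space which meet at a small angle $\epsilon$, and that $a \in M_0$ is a unit vector. The projection of $a$ to $M_n$ then has length $(\cos \epsilon)^n$. So the walk eventually forgets $a$, but by making $\epsilon$ small we can make this take arbitrarily long. In \S \ref{s:mix} we will see that in a low theory no single formula can record such slow forgetting.}
\end{disc}

\begin{claim} \label{c:exists}
Let $d_0, d_1$ enumerate models. Then there are tuples $d_i$ for $i \geq 2$ and an automorphism $\sigma$ with $\sigma(d_i) = d_{i+2}$ for all $i$, such that the models enumerated by the $d_i$'s form a walk with $\sigma$. Moreover each $d_i d_{i+1}$ has the same type as $d_0 d_1$ or as $d_1 d_0$.
\end{claim}

\begin{proof}
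We choose $d_n$ by induction on $n \geq 2$ so that
\begin{equation} \label{e:ind}
d_2 \cdots d_n \equiv d_0 \cdots d_{n-2} \quad \mbox{ and } \quad d_n \ind_{d_{n-1}} d_0 \cdots d_{n-1}.
\end{equation}
First choose $d_2 \equiv_{d_1} d_0$ with $d_2 \ind_{d_1} d_0$, and then $d_3 \equiv_{d_2} d_1$ with $d_3 \ind_{d_2} d_0 d_1$. As $d_2 d_3 \equiv d_2 d_1 \equiv d_0 d_1$, (\ref{e:ind}) holds so far. For $n \geq 4$, use the inductive hypothesis and extension to find $d_n$ satisfying the first half of (\ref{e:ind}) with $d_n \ind_{d_2 \cdots d_{n-1}} d_0 d_1$. The second half of (\ref{e:ind}) for $n-2$ gives $d_n \ind_{d_{n-1}} d_2 \cdots d_{n-1}$ by invariance. Transitivity now gives the second half for $n$.

By the first half of (\ref{e:ind}), $d_i \mapsto d_{i+2}$ extends to an automorphism $\sigma$. The second half gives $d_{j+1} \ind_{d_i \cdots d_j} d_0 \cdots d_i$ for $j \geq i$, and \ref{d:walk}(a) follows by transitivity. Lastly $d_i d_{i+1} \equiv d_{i+2} d_{i+1}$ holds for $i = 0,1$ by construction, and so for all $i$ by applying $\sigma$. This is \ref{d:walk}(c), and it also yields the last sentence of the claim.
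\end{proof}

\begin{claim} \label{c:ultra}
Suppose $T$ is low and $\de$ is an ultrafilter on $\omega$. For each $n$ let $\langle M^n_i : i < \omega \rangle$, $\sigma_n$ be a walk, contained in a model $N_n = \sigma_n(N_n)$. Embed $\prod_n N_n/\de$ elementarily in $\mon$, and extend $\prod_n \sigma_n/\de$ to an automorphism $\sigma^*$. For $i = \langle i_n : n < \omega \rangle/\de$ in $J = \omega^\omega/\de$, let $M^*_i = \prod_n M^n_{i_n}/\de$. Then $\langle M^*_i : i \in J \rangle$, $\sigma^*$ is a walk indexed by $J$.
\end{claim}

\begin{proof}
Conditions (b) and (c) follow from {\L}o\'s's theorem; note that (c) just says that $b b' \equiv \sigma(b) b'$ for all finite $b \subseteq M_i$ and $b' \subseteq M_{i+1}$. For (a), suppose $\varphi(b,b')$ holds, where $b \subseteq M^*_{\leq i}$ and $b' \subseteq M^*_{\geq i}$ are finite. For $\de$-almost all $n$, the representatives satisfy $\varphi(b_n,b'_n)$, $b_n \subseteq M^n_{\leq i_n}$ and $b'_n \subseteq M^n_{\geq i_n}$, so $\varphi(x,b'_n)$ does not fork over $M^n_{i_n}$. By Claim \ref{c:los}, $\varphi(x,b')$ does not fork over $M^*_i$.
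\end{proof}

\vspace{5mm}

\section{A mixing result for walks} \label{s:mix}

We first show that after a nonstandard amount of time, whatever a walk still remembers about a finite tuple is fixed by $\sigma$. This is where reversibility is used.

\begin{claim} \label{c:long}
Let $\langle M_i : i \in J \rangle$, $\sigma$ be a walk, let $a \subseteq M_0$ be finite, and suppose $t \in J$ has uncountably many predecessors. Then:
\begin{enumerate}
\item there are $i$ with $2 \leq i < t$ and a hyperimaginary $w \in \dcl(M_i)$ such that $\sigma(w) = w$ and $a \ind_w M_{\geq i}$;
\item $a \ind_{M_{t+2}} M_t$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) For $i \leq j$ we have $a \ind_{M_i} M_j$, so for all $\psi, m$,
\[ D(a/M_i,\psi,m) = D(a/M_i M_j,\psi,m) \leq D(a/M_j,\psi,m). \]
Thus $i \mapsto D(a/M_i,\psi,m)$ is nondecreasing and takes finitely many values. So there are only finitely many $i$ at which its values at $i$ and $i+1$ differ. There are countably many pairs $(\psi,m)$, so we may choose $i$ with $2 \leq i < t$ at which none of these functions changes. By the displayed equation for $j = i+1$, we get $a \ind_{M_{i+1}} M_i$.

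Let $w = \bdd(M_i) \cap \bdd(M_{i+1})$. Since also $a \ind_{M_i} M_{i+1}$, Fact \ref{f:basic}(4) gives $a \ind_w M_i M_{i+1}$. Together with $a \ind_{M_i} M_{\geq i}$ this gives $a \ind_w M_{\geq i}$.

As $M_i$ and $M_{i+1}$ are models, $w$ belongs to both $\dcl(M_i)$ and $\dcl(M_{i+1})$. Let $\tau$ be the automorphism from \ref{d:walk}(c). Then $\sigma(w) = \tau(w)$ because $\sigma$ and $\tau$ agree on $M_i$, and $\tau(w) = w$ because $\tau$ fixes $M_{i+1}$.

(2) As $w \in \dcl(M_i)$ and $i < t$, we have $w \ind_{M_t} M_{t+2}$. The automorphism $\sigma$ fixes $w$ and maps $M_t$ onto $M_{t+2}$, so by Claim \ref{c:drift}, $w \ind_{M_{t+2}} M_t$. By (1), $a \ind_{w M_{t+2}} M_t$. Now apply transitivity.
\end{proof}

The point of the next theorem is that $n$ depends only on the formula.

\begin{theorem} \label{t:mix}
Suppose $T$ is low. For every formula $\varphi(x,y)$ there is $n = n(\varphi) < \omega$ such that for every walk $\langle M_i : i < \omega \rangle$ and every $a \subseteq M_0$: if $\varphi(x,a)$ does not fork over $M_n$, then it does not fork over $\bdd(M_0) \cap \bdd(M_1)$.
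\end{theorem}

\begin{proof}
We may take $y$ to be finite. Fix a nonprincipal ultrafilter $\de$ on $\omega$ and let $J = \omega^\omega/\de$. Recall that every nonstandard element of $J$ has $2^{\aleph_0}$ predecessors. We pass to ultraproducts twice.

\br
\noindent\emph{Part I. There is $n$ such that, for every walk and every $a \subseteq M_0$, if $\varphi(x,a)$ does not fork over $M_n$ then it does not fork over any $M_j$.}

By \ref{d:walk}(a) and Observation \ref{o:base}, the $j$ for which $\varphi(x,a)$ does not fork over $M_j$ form an initial segment of $\omega$. So if no $n$ works, then for each $n$ there are a walk $\langle M^n_i : i < \omega \rangle$, a tuple $a_n \subseteq M^n_0$ and $t_n \geq n$ such that $\varphi(x,a_n)$ does not fork over $M^n_{t_n}$ but forks over $M^n_{t_n+2}$.

Form the walk $\langle M^*_i : i \in J \rangle$ of Claim \ref{c:ultra}, and let $a$ and $t$ be the classes of $\langle a_n : n < \omega \rangle$ and $\langle t_n : n < \omega \rangle$. By Claim \ref{c:los}, $\varphi(x,a)$ does not fork over $M^*_t$ but forks over $M^*_{t+2}$. However $t$ is nonstandard, so $a \ind_{M^*_{t+2}} M^*_t$ by Claim \ref{c:long}(2). This contradicts Observation \ref{o:base}.

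\br
\noindent\emph{Part II. If $\langle M_i : i < \omega \rangle$, $\sigma$ is a walk, $a \subseteq M_0$, and $\varphi(x,a)$ does not fork over any $M_j$, then it does not fork over $\bdd(M_0) \cap \bdd(M_1)$.}

Let $N = \sigma(N)$ be a model containing the walk. Apply Claim \ref{c:ultra} with this same walk at every index, embedding $N^\omega/\de$ in $\mon$ over $N$. We obtain a walk $\langle M^*_i : i \in J \rangle$, $\sigma^*$ in which $M_j \preceq M^*_j$ for $j < \omega$, and $\sigma^*$ agrees with $\sigma$ on $N$. Claim \ref{c:long}(1) gives $i \geq 2$ and $w \in \dcl(M^*_i)$ such that $\sigma^*(w) = w$ and $a \ind_w M^*_i$. By Claim \ref{c:los}, $\varphi(x,a)$ does not fork over $M^*_i$, so by Observation \ref{o:base},
\begin{equation} \label{e:w}
\varphi(x,a) \mbox{ does not fork over } w.
\end{equation}

It remains to return from $w$ to the original models. The type of $M^*_2$ over $N$ is finitely satisfiable in $M_2$, so $M_0 \ind_{M_2} M^*_2$. Also $M_0 \ind_{M^*_2} M^*_i$, since $i \geq 2$. Therefore $w \ind_{M_2} M_0$. The inverse of $\sigma^*$ fixes $w$ and maps $M_2$ onto $M_0$, so Claim \ref{c:drift} gives $w \ind_{M_0} M_2$ as well.

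Let $f = \bdd(M_0) \cap \bdd(M_2)$. By Fact \ref{f:basic}(4), $w \ind_f M_0 M_2$, and in particular $a \ind_f w$. By (\ref{e:w}) and Observation \ref{o:base}, $\varphi(x,a)$ does not fork over $f$. Finally $M_0 \ind_{M_1} M_2$ implies $f \in \bdd(M_1)$. So $f \in \bdd(M_0) \cap \bdd(M_1)$, which suffices.
\end{proof}

\vspace{5mm}

\section{Minimal bases are locally bounded}

Suppose $\varphi(x,a)$ does not fork over a hyperimaginary $e$. In this section we shrink $e$ as far as this condition allows, and use Theorem \ref{t:mix} to show that what remains cannot be deformed slightly.

\begin{defn} \label{d:minimal}
A boundedly closed hyperimaginary $c$ is a \emph{minimal base} for $\varphi(x,a)$ when $\varphi(x,a)$ does not fork over $c$, and for every $f \in \bdd(c)$ over which it does not fork, $c \in \bdd(f)$.
\end{defn}

\begin{claim} \label{c:minimal}
If $\varphi(x,a)$ does not fork over $e$, then it has a minimal base $c \in \bdd(e)$.
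\end{claim}

\begin{proof}
Up to interdefinability there is only a set of boundedly closed $c \in \bdd(e)$. By Zorn's lemma it suffices to consider a chain $\{ c_\alpha \}$ of these, over each of which $\varphi(x,a)$ does not fork, and to show that it does not fork over $c = \bigcap_\alpha \bdd(c_\alpha)$. Choose a model $M \supseteq a$ with $e \in \dcl(M)$. The sets
\[ X_\alpha = \{ b : \varphi(b,a) \mbox{ and } b \ind_{c_\alpha} M \} \]
are nonempty, type-definable over $M$, and form a chain. So some $b$ lies in all of them, and then $b \ind_c M$ by Fact \ref{f:basic}(4).
\end{proof}

We need a way of saying that two conjugates of $c$ are close.

\begin{ntn} \label{n:pres}
Let $c$ be boundedly closed. A \emph{presentation} of $c$ is an enumeration $d_*$ of a model with $c \in \dcl(d_*)$. Given a presentation:
\begin{enumerate}
\item[(a)] Let $q = \tp(d_*)$. For $d \models q$, let $c(d)$ be the image of $c$ under any automorphism taking $d_*$ to $d$.
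\item[(b)] For $d, d' \models q$, let $E(d,d')$ mean $c(d) = c(d')$, or equivalently $d' \equiv_{c(d)} d$. This is a type-definable equivalence relation, and $c$ is interdefinable with $d_*/E$.
\item[(c)] A \emph{neighborhood} is a symmetric formula $\theta(y,y')$ which holds of all $E$-equivalent pairs. A \emph{$\theta$-path of length $m$} is a sequence of $m+1$ realizations of $q$ whose consecutive terms satisfy $\theta$.
\item[(d)] A pair $(d,d')$ of realizations of $q$ is \emph{free} if $d \ind_{c(d)} d'$ and $d' \ind_{c(d')} d$.
\end{enumerate}
\end{ntn}

\begin{obs} \label{o:pres} In the context of $\ref{n:pres}$:
\begin{enumerate}
\item For every neighborhood $\theta_0$ and $m < \omega$ there is a neighborhood $\theta$ such that the endpoints of any $\theta$-path of length $\leq m$ satisfy $\theta_0$.
\item If $\langle d_j b_j : j < \omega \rangle$ is indiscernible, $d_0 \models q$ and $E(d_0,d_1)$, then the sequence is indiscernible over $c(d_0)$.
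\item ``$d \models q$ and $d \ind_{c(d)} b$'' is a type-definable condition on the pair $(d,b)$. In particular freeness is type-definable.
\item For any $d, d' \models q$ there is a free pair $(d_0,d_1)$ with $E(d,d_0)$ and $E(d',d_1)$. For any such pair, $\bdd(d_0) \cap \bdd(d_1) = \bdd(c(d)) \cap \bdd(c(d'))$.
\end{enumerate}
\end{obs}

\begin{proof}
(1) is compactness. For (2), all the $d_j$ are $E$-equivalent, so an automorphism taking one increasing subsequence to another fixes $c(d_0)$.

For (3), fix a Morley sequence $I$ in $\tp(d_*/c)$. Then $d \ind_{c(d)} b$ if and only if some sequence $I' \equiv I$ starts with $d$ and is indiscernible over $b$. [Why? Any $I' \equiv I$ which starts with $d$ is a Morley sequence over $c(d)$. So the forward direction is the usual characterization of nondividing, and the converse is Kim's lemma.]

For (4), write $c_0 = c(d)$ and $c_1 = c(d')$. Choose $d_0 \equiv_{c_0} d$ with $d_0 \ind_{c_0} c_1$, and then $d_1 \equiv_{c_1} d'$ with $d_1 \ind_{c_1} d_0$. Then $d_0 \ind_{c_0 c_1} d_1$, so $d_0 \ind_{c_0} d_1$, and the pair is free. The last assertion follows from Fact \ref{f:basic}(1).
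\end{proof}

\begin{defn} \label{d:lb}
A boundedly closed hyperimaginary $c$ is \emph{locally bounded} if for some presentation there is a neighborhood $\theta$ such that, for all $d, d' \models q$,
\[ \theta(d,d') \implies \bdd(c(d)) = \bdd(c(d')). \]
\end{defn}

In other words, sufficiently close conjugates of $c$ differ only in how they are enumerated. Note that since $c(d)$ and $c(d')$ are boundedly closed, the conclusion makes them interdefinable.

\begin{lemma} \label{l:lb}
Suppose $T$ is low and $c$ is a minimal base for $\varphi(x,a)$. Then $c$ is locally bounded.
\end{lemma}

\begin{proof}
Choose a presentation $d_*$ containing $a$. Adding dummy variables, write the formula as $\varphi(x,d_*)$. Then for every $d \models q$, $c(d)$ is a minimal base for $\varphi(x,d)$.

First, there is a neighborhood $\theta_0$ such that:
\begin{quotation}
\noindent $(\star)$ if $\langle d^j : j < \omega \rangle$ is an indiscernible sequence of realizations of $q$ and $\theta_0(d^0,d^1)$ holds, then $\{ \varphi(x,d^j) : j < \omega \}$ is consistent.
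\end{quotation}
Otherwise there is a counterexample for each neighborhood, and by lowness its first $k(\varphi)$ instances are already inconsistent. By compactness there is then a counterexample with $E(d^0,d^1)$. By \ref{o:pres}(2) it witnesses that $\varphi(x,d^0)$ divides over $c(d^0)$, a contradiction.

Let $n = n(\varphi)$ be given by Theorem \ref{t:mix}. Choose a neighborhood $\theta$ such that the endpoints of any $\theta$-path of length $\leq 6n$ satisfy $\theta_0$. We show that $\theta$ is as required in \ref{d:lb}.

Suppose $d, d' \models q$ and $\theta(d,d')$. Let $(d_0,d_1)$ be a free pair as in \ref{o:pres}(4). Then $d_0, d, d', d_1$ is a $\theta$-path of length $3$. Extend $d_0, d_1$ to a walk $\langle d_i : i < \omega \rangle$ by Claim \ref{c:exists}. Each $d_i d_{i+1}$ has the type of $d_0 d_1$ or of $d_1 d_0$, so there is a $\theta$-path of length $3n$ from $d_0$ to $d_n$. Hence any two realizations of $\tp(d_0/d_n)$ are connected by a $\theta$-path of length $6n$, and so satisfy $\theta_0$. By $(\star)$, $\varphi(x,d_0)$ does not fork over $d_n$.

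Now Theorem \ref{t:mix} tells us that $\varphi(x,d_0)$ does not fork over
\[ \bdd(d_0) \cap \bdd(d_1) = \bdd(c(d)) \cap \bdd(c(d')). \]
Since $c(d) = c(d_0)$ is a minimal base for this formula, $c(d) \in \bdd(c(d'))$. As $\theta$ is symmetric, also $c(d') \in \bdd(c(d))$.
\end{proof}

\vspace{5mm}

\section{An elimination result for low theories}

The next lemma adapts Buechler's argument \cite{buechler}, which corresponds to the case $c = \bdd(\emptyset)$. The idea is that for independent parameters, whether a conjunction of two instances forks depends only on their separate types over the base, and lowness makes this condition both open and closed. The proof does not use the countability of $T$.

\begin{lemma} \label{l:elim}
Suppose $T$ is low and $c$ is locally bounded. Then $c$ is eliminable.
\end{lemma}

\begin{proof}
Fix a presentation as in \ref{d:lb}, and let $\theta$ be any neighborhood small enough to witness \ref{d:lb}. We will find a $\emptyset$-definable equivalence relation $E_\theta$ such that, on realizations of $q$,
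\begin{equation} \label{e:goal}
E \subseteq E_\theta \subseteq E \circ \theta \circ E.
\end{equation}
This suffices: by \ref{o:pres}(1) the intersection of the $E_\theta$'s is then $E$ on $q$, so $c$ is interdefinable with the set of imaginaries $d_*/E_\theta$.

By compactness there are a neighborhood $\theta'$ and a formula $\chi \in q$ such that, letting $\psi(x,y) = \chi(x) \land \theta'(x,y)$, for all $d, d' \models q$,
\begin{equation} \label{e:psi}
\exists x (\psi(x,d) \land \psi(x,d')) \implies \theta(d,d').
\end{equation}
Note that $\psi$ holds of all $E$-equivalent pairs. Call a pair $(d,d')$ of realizations of $q$ \emph{joined} if $\psi(x,d) \land \psi(x,d')$ does not fork over $c(d)$. Call two pairs \emph{equivalent} if they are $E$-equivalent in each coordinate. Define
\begin{align*}
R^+ &= \{ (d,d') : (d,d') \mbox{ is equivalent to a free pair which is joined} \}, \\
R^- &= \{ (d,d') : (d,d') \mbox{ is equivalent to a free pair which is not joined} \}.
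\end{align*}
By \ref{o:pres}(4), every pair of realizations of $q$ is in $R^+$ or in $R^-$. We check three things.

\br
\noindent (a) \emph{$R^+$ and $R^-$ are disjoint.} Let $(d_0,d_1)$ and $(d'_0,d'_1)$ be equivalent free pairs, the first of them joined, and write $c_0 = c(d_0)$. By (\ref{e:psi}) and the choice of $\theta$, $c(d_1)$ is interdefinable with $c_0$. Thus $d'_\ell \equiv_{c_0} d_\ell$ for $\ell = 0,1$, and $d'_0 \ind_{c_0} d'_1$. Let $b \ind_{c_0} d_0 d_1$ satisfy $\psi(b,d_0) \land \psi(b,d_1)$, and choose $b_\ell$ with $b_\ell d'_\ell \equiv_{c_0} b d_\ell$. As $c_0$ is boundedly closed, the independence theorem gives $b' \ind_{c_0} d'_0 d'_1$ satisfying $\psi(b',d'_0) \land \psi(b',d'_1)$. So the second pair is joined too.

\br
\noindent (b) \emph{$R^-$ is type-definable.} Let $k$ be given by lowness for the formula $\psi(x,y) \land \psi(x,y')$. By \ref{o:pres}(2), a pair $(d,d')$ is not joined if and only if it begins an indiscernible sequence $\langle d_j d'_j : j < \omega \rangle$ such that $E(d_0,d_1)$ and $\bigwedge_{j<k} (\psi(x,d_j) \land \psi(x,d'_j))$ is inconsistent. This condition is type-definable, as are freeness and $E$, and projections of type-definable sets are type-definable.

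\br
\noindent (c) \emph{$R^+$ is type-definable.} We claim that a free pair $(d,d')$ is joined if and only if there is $b$ such that
\begin{equation} \label{e:joined}
\psi(b,d) \land \psi(b,d'), \qquad d \ind_{c(d)} d' b, \qquad d' \ind_{c(d')} b.
\end{equation}
Indeed, on either side of the equivalence the conjunction is consistent, so $c(d)$ and $c(d')$ are interdefinable by (\ref{e:psi}). Both sides then say that for some solution $b$, the triple $b, d, d'$ is independent over $c(d)$. By \ref{o:pres}(3), condition (\ref{e:joined}) is type-definable.

\br
By (a), (b), (c) and compactness, some formula $\rho(y,z)$ defines $R^+$ on the realizations of $q$. Since $R^+$ is invariant under $E$, by compactness there is $\chi' \in q$ such that whenever $d, d' \models q$ are $E$-equivalent, $\rho(d,z) \leftrightarrow \rho(d',z)$ holds for all $z$ satisfying $\chi'$. Let
\[ E_\theta(y,y') := \forall z \left( \chi'(z) \rightarrow (\rho(y,z) \leftrightarrow \rho(y',z)) \right). \]
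This is a $\emptyset$-definable equivalence relation which contains $E$.

For the second inclusion in (\ref{e:goal}), observe that $R^+$ is reflexive. [Why? If $(d_0,d_1)$ is free and $E(d_0,d_1)$, then any $d_2$ in the same $E$-class with $d_2 \ind_{c(d_0)} d_0 d_1$ shows that the pair is joined.] So if $d, d' \models q$ and $E_\theta(d,d')$, taking $z = d'$ gives $(d,d') \in R^+$. By (\ref{e:psi}), $R^+ \subseteq E \circ \theta \circ E$. This proves (\ref{e:goal}).
\end{proof}

\begin{theorem} \label{t:main}
Every low theory, in a language of any size, eliminates hyperimaginaries.
\end{theorem}

\begin{proof}
Suppose first that $T$ is countable. Let $e$ be a hyperimaginary, and let $A$ be the set of all imaginaries in $\bdd(e)$.

\br
\noindent\emph{Step 1: $e \in \bdd(A)$.} Suppose $\varphi(x,a)$ does not fork over $e$. By Claim \ref{c:minimal} it has a minimal base $c \in \bdd(e)$. By Lemmas \ref{l:lb} and \ref{l:elim}, $c$ is interdefinable with a set of imaginaries, which must be a subset of $A$. So $\varphi(x,a)$ does not fork over $A$.

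Now choose a model $M$ with $e \in \dcl(M)$, so also $A \subseteq \dcl(M)$. Choose $M' \equiv_e M$ with $M' \ind_e M$. No formula of $\tp(M'/M)$ forks over $e$, so none forks over $A$. That is, $M' \ind_A M$. Since $e$ lies in both $\dcl(M)$ and $\dcl(M')$, we get $e \in \bdd(A)$.

\br
\noindent\emph{Step 2: $e \in \dcl(A)$.} This is Buechler's theorem, which we can read off from Lemma \ref{l:elim}. Expand $T^{\eq}$ by constants for $A$. The new theory is low, and its $\bdd(\emptyset)$ is trivially locally bounded, hence eliminable. Each imaginary of the new theory is interdefinable over $A$ with an imaginary of $T$. So $\bdd(A)$ is interdefinable with the set of imaginaries it contains, and this set is $A$.

\br
\noindent\emph{Step 3: $e$ is eliminable.} The argument is that of Lascar and Pillay \cite{LP}. The orbit over $e$ of a finite tuple from $A$ is small and type-definable, hence finite. Let $A_0 \subseteq \dcl(e)$ be the set of codes of these finite orbits. Suppose an automorphism $g$ fixes $A_0$ pointwise. Then $g(u) \equiv_e u$ for each finite tuple $u$ from $A$, so by compactness some automorphism $g'$ fixes $e$ and agrees with $g$ on $A$. By Step 2, $g(e) = g'(e) = e$. So $e$ is interdefinable with $A_0$.

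\br
Finally, let $T$ be arbitrary. Every hyperimaginary is interdefinable with a set of hyperimaginaries $a/E$ in which $a$ is countable and $E$ is defined by countably many formulas (see \cite{LP} or \cite{casanovas}). Such an $a/E$ is a hyperimaginary of a countable reduct $T_0$, which is low. So $E$ agrees with an intersection of definable equivalence relations on the $T_0$-type of $a$, and therefore on its $T$-type.
\end{proof}

\vspace{5mm}

\section{Consequences for low theories and for Keisler's order}

\begin{cor} \label{c:cb}
Let $T$ be low. Then the canonical base of every Lascar strong type is interdefinable with a set of imaginaries, and forking coincides with thorn-forking in $T^{\eq}$.
\end{cor}

\begin{proof}
The first statement is a case of Theorem \ref{t:main}. The second holds in every simple theory which eliminates hyperimaginaries; see \cite{EO}.
\end{proof}

\begin{cor} \label{c:groups}
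Let $T$ be low and let $G$ be a group definable over $A$. Every subgroup $H \leq G$ which is type-definable over $A$ is an intersection of $A$-definable subgroups. In particular $G^{00}_A = G^0_A$.
\end{cor}

\begin{proof}
We use the familiar device of adding an affine copy of $G$. Name the elements of $A$, and add a new sort $X$, a copy of $G$ whose only structure is the action of $G$ by left multiplication. The resulting theory is interpretable in $T$ over $A$, so it is low. Right translations of $X$, extended by the identity on the old sorts, are automorphisms. So all elements of $X$ have the same type over the old sorts.

The relation $x' \in H \cdot x$ is a type-definable equivalence relation on the complete type $X$. By Theorem \ref{t:main} it is an intersection of definable equivalence relations $E_i$. The set $H_i = \{ g \in G : E_i(x, g \cdot x) \}$ does not depend on $x \in X$. So it is a subgroup of $G$, definable over $A$ in $T$, and $H = \bigcap_i H_i$. If $H$ has bounded index, then each $H_i$ has finite index.
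\end{proof}

Recall that for complete countable theories, $T_1 \tlf T_2$ in Keisler's order \cite{keisler} if every regular ultrafilter which is good for $T_2$ is good for $T_1$. Here an ultrafilter on $\lambda$ is \emph{good for} $T$ if it gives $\lambda^+$-saturated ultrapowers of models of $T$. Ulrich \cite{ulrich} proved in ZFC that there is a regular ultrafilter which is good for exactly the low theories, and that there is a $\tlf$-minimum theory $T_{\mathrm{cas}}$ among those which are not low. Combining this with Theorem \ref{t:main}, saturation of a single ultrapower can guarantee elimination of hyperimaginaries.

\begin{theorem} \label{t:keisler} \emph{ }
\begin{enumerate}
\item There is a regular ultrafilter $\de$ such that every countable theory for which $\de$ is good eliminates hyperimaginaries and satisfies $\ref{c:cb}$ and $\ref{c:groups}$.
\item The same conclusions hold for every theory which is $\tlf$ some low theory. In particular they hold for every theory in, or below, the class of the random graph or of any of the rank one theories of \cite{MS-inf}, \cite{MS-new}, \cite{MS-cont}.
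\item If a countable theory $T$ does not eliminate hyperimaginaries, then $T_{\mathrm{cas}} \tlf T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\de$ be Ulrich's ultrafilter. Then the theories in (1) and (2) are low, while by Theorem \ref{t:main} the theory in (3) is not.
\end{proof}

We end with two questions. Casanovas and Wagner \cite{CW} call a theory \emph{short} if no single formula has an infinite dividing chain. This class contains both the low and the supersimple theories. Our proof uses the uniform bound $k(\varphi)$ in Claim \ref{c:los}, in Lemma \ref{l:lb} and in Lemma \ref{l:elim}, so it does not apply to them as it stands.

\begin{qst}
Do short theories eliminate hyperimaginaries?
\end{qst}

\begin{qst}
In a low theory, is every type-definable group in finitely many variables a subgroup of a definable group?
\end{qst}

\end{document}
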